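\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{proposition}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\JJ}{\mathbf J}
\newcommand{\one}{\mathbf 1}
\newcommand{\Jord}{\operatorname{Jord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\EP}{\operatorname{EP}}
\newcommand{\claim}[2]{\begin{itemize}\item Claim #1: #2\end{itemize}}

\title{Discrete series of covers of general spin groups\\ and other reductive groups}
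\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kim and Mati\'c classified the discrete series of split odd general spin groups over $p$-adic fields by M{\oe}glin--Tadi\'c admissible triples. We classify, modulo cuspidal data, the discrete series of every finite central extension of every connected reductive group over a non-archimedean local field of any characteristic. For groups of classical type the main invariants are Jordan blocks and signs, admissibility is a closed numerical condition, and the representations are related by embeddings of M{\oe}glin--Tadi\'c type. No hypothesis on cuspidal reducibility is used. This generality is needed: we show that the Basic Assumption fails for the double cover of $GSpin_9$, which has discrete series with non-integral Jordan blocks.
\end{abstract}

\section{Introduction}

Harmonic analysis on a reductive group over a non-archimedean local field, and on its metaplectic covers, is built from the discrete series. For classical groups in characteristic zero, M{\oe}glin and Tadi\'c \cite{Mo1,MT} described these representations, modulo cuspidal data, by admissible triples. Kim and Mati\'c \cite[Theorem~1.1]{KM} proved such a classification for the split odd general spin groups, again in characteristic zero. Both proofs start from the Basic Assumption, a consequence of the trace formula \cite{Mo2}, which says in particular that cuspidal reducibility points are half-integers.

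In this paper the field is any non-archimedean local field, the group is any finite central extension of any connected reductive group, and nothing is assumed about reducibility points. This includes all covers of odd and even general spin groups, of similitude groups, and of their inner forms.

The closest later work is the following. Aubert, Moussaoui and Solleveld \cite{AMS} recover the M{\oe}glin--Tadi\'c classification from Hecke algebras for linear classical and general spin groups. They use M{\oe}glin's results on cuspidal representations and, in positive characteristic, an additional hypothesis. For any linear group, Solleveld \cite{So1}, building on Heiermann \cite{He1}, reduces representations of finite length to modules over twisted graded Hecke algebras, and Opdam and Solleveld \cite{OS} classify the discrete series of graded Hecke algebras. For linear groups, a bijection as in Theorem \ref{general}, without the embeddings, can be assembled from \cite{So1} and \cite{OS}. Among nonlinear groups, see \cite{KLZ} for the Kazhdan--Patterson covers of $GL_n$ and \cite{Che} for $Mp_{2n}$. Heiermann and Wu \cite{HW} compute the Hecke algebras of those covers of general linear, symplectic, orthogonal and unitary groups whose Levi subgroups decompose. The double cover of $GSpin_{2n+1}$ does not have decomposed Levi subgroups. For arbitrary covers the corank one theory is due to Flikkema and Solleveld \cite{FS} and to Heiermann \cite{He2}, and it is our starting point.

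Our approach departs from \cite{KM} in two ways. First, we make a graded Hecke algebra act on the Jacquet module, by an argument which does not need the factors of a Levi subgroup to commute. Second, we let the reducibility point $m$ vary. For $2m\notin\Z$ a short Jacquet module computation constructs all discrete series, and half-integral $m$ is reached by a limit. The signs then record the directions in which the Jordan blocks move with $m$, so the rule for restricting the $\epsilon$-function, the longest step in \cite{KM}, becomes automatic.

Several ideas are borrowed. Deforming the parameter, indexing by partitions and counting with the Euler--Poincar\'e pairing come from \cite{OS}; see also \cite{Sl,CK}. Limits of discrete series are used as an orthonormal basis in \cite{CO}. Lemma \ref{extend}, and the analysis of non-tempered subquotients in Theorem \ref{hecke}, adapt arguments of \cite[Section~3]{KM}, the latter credited there to Mui\'c.

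We now state the results.

\begin{definition}\label{adm}
Let $m\ge0$ be real and put $J_0=\{2m-1,2m-3,\dots\}\cap\R_{>0}$. An \emph{$m$-admissible pair} is a finite set $J\subset\R_{>0}$ with a function $\eta:J\to\{\pm1\}$ such that
\[
\eta(a)\,a\in 2m+1+2\Z\quad(a\in J),\qquad \Bigl|\,m-\sum_{a\in J}\eta(a)\Bigr|\le\frac12 .
\]
Its \emph{rank} is $\frac12\bigl(\sum_{a\in J}a-\sum_{a\in J_0}a\bigr)$. For $a\in J$, let $a_-$ be the largest smaller element of $J$, if there is one. If $m\in\frac12+\Z$ we also put $(\min J)_-=0$ and $\eta(0)=2\bigl(m-\sum_{a\in J}\eta(a)\bigr)$. When $a_-$ is defined, set
\[
\epsilon(a_-,a)=-\eta(a_-)\eta(a).
\]
If $\epsilon(a_-,a)=1$, the restriction of $\eta$ to $J\setminus\{a_-,a\}$ is again $m$-admissible. We call it the \emph{subordinated pair}.
\end{definition}

Let $G$ be a finite central extension of a connected reductive group. A \emph{cuspidal pair} $(M,\tau)$ consists of a Levi subgroup and an irreducible unitary cuspidal representation of it. We fix a representative of each conjugacy class of cuspidal pairs, and a parabolic subgroup $P$ with Levi factor $M$. Write $\tau_\lambda$, $\lambda\in\fa_M^*$, for the real twists of $\tau$.

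The corank one reducibilities of the $\tau_\lambda$ away from the unitary axis lie on hyperplanes $h_\alpha(\lambda)=1$, where $\alpha$ runs over a root system $\Sigma$. The stabilizer of $\tau$ in $N_G(M)/M$ is $W_\Sigma\rtimes R$, and its projective action on $\tau$ gives a $2$-cocycle $\natural$ of $R$. These are the cuspidal data; see Sections 2 and 3. On an irreducible component of $\Sigma$ of type $B_n$ or $C_n$ we choose coordinates in which the simple $h_\alpha$ are $x_1-x_2,\dots,x_{n-1}-x_n,\,x_n/m$, with $m>0$. In type $D_n$ the last of these is replaced by $x_{n-1}+x_n$. A \emph{label} $\xi$ assigns to each component:
\begin{itemize}
\item in type $A_n$, no datum;
\item in type $B_n$ or $C_n$, an $m$-admissible pair of rank $n$;
\item in type $D_n$, a $0$-admissible pair of rank $n$, up to $\eta\mapsto-\eta$;
\item in an exceptional type, a discrete series of its graded Hecke algebra. These finite lists are given in \cite{KL} for $E_6,E_7,E_8$ and in \cite{OS} for $F_4,G_2$.
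\end{itemize}
The last case does not occur when the relative root system of $G$ is classical. A label defines a module over the graded Hecke algebra of $\Sigma$, also denoted by $\xi$. The group $R$ permutes the labels, and $R_\xi$ denotes a stabilizer.

\begin{thrm}\label{general}
Let $F$ be any non-archimedean local field and $G$ any finite central extension of the $F$-points of a connected reductive group. The discrete series $\sigma$ of $G$ are in bijection with the triples $(\tau,\xi,\kappa)$, where $(M,\tau)$ is one of the chosen cuspidal pairs, $\Sigma$ has rank $\dim\fa_M/\fa_G$, $\xi$ is a label, $\kappa$ is a simple module of $\C[R_\xi,\natural]$, and $(\xi,\kappa)$ is taken up to $R$-conjugacy. The following holds.
\begin{enumerate}[(1)]
\item The multiplicity of $\tau_\lambda$ in the Jacquet module $r_P\sigma$ is $\dim\kappa$ times the multiplicity of the weight $\lambda$ in $\bigoplus_{\xi'\in R\xi}\xi'$. (Theorem \ref{hecke} reads $J$ and $\epsilon$ from the weights.)
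\item Suppose that a component carries $(J,\eta)$ and that $\epsilon(a_-,a)=1$. Put $\ell=(a+a_-)/2$, and let $Q$ be the maximal parabolic subgroup defined by $x_1+\dots+x_\ell\in\fa_M$, with Levi factor $L\supset M$. Then $\sigma\hookrightarrow i_Q(\sigma'_\lambda)$, where $\lambda=\frac{a-a_-}{4}(1^\ell,0,\dots,0)$ and $\sigma'$ is a discrete series of $L$ attached to $\tau$ and to the label in which $(J,\eta)$ is replaced by the subordinated pair.
\end{enumerate}
\end{thrm}

When the factors of Levi subgroups commute, we determine $\Sigma$, $R$ and $\natural$ for odd general spin groups, and the result takes the shape of \cite[Theorem~1.1]{KM}. Let $V_0$ be an anisotropic nondegenerate quadratic space of odd dimension (semiregular in characteristic $2$), and let $V_n=V_0\perp H_1\perp\dots\perp H_n$ with hyperbolic planes $H_i$. A \emph{decomposed tower} is a chain $G_0\subset G_1\subset\cdots$ of central extensions of the groups $GSpin(V_n)$ by one finite group $\mu\subset\C^\times$, such that in every standard Levi subgroup $GL_{d_1}\times\dots\times GL_{d_r}\times GSpin(V_k)$ the preimages of distinct factors commute. Examples are the linear groups, and the pull-backs of Matsumoto's covers of $SL(V_n)$. Representations are taken to be genuine.

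Let $\rho$ and $\sigma_c$ be irreducible unitary cuspidal representations of $\widetilde{GL}_{d_\rho}$ and $G_{n_0}$. There is a unique positive power $\nu_\rho$ of $\nu=|\det|$ such that $\nu_\rho\rho\times\rho$ reduces (Lemma \ref{tower}). For $a+b\in2\Z_{>0}$ put
\[
\delta_\rho(b,a)=\delta\bigl([\nu_\rho^{-\frac{b-1}2}\rho,\ \nu_\rho^{\frac{a-1}2}\rho]\bigr).
\]
Call $\rho$ \emph{self-dual} if the nontrivial Weyl element fixes $\rho\otimes\sigma_c$. Then $\nu_\rho^{m_\rho}\rho\rtimes\sigma_c$ reduces for a unique real $m_\rho\ge0$. An \emph{admissible triple} $(\Jord,\sigma_c,\eta)$ consists of $\sigma_c$ and an $m_\rho$-admissible pair $(\Jord_\rho,\eta_\rho)$ for every self-dual $\rho$, whose rank $n_\rho$ is zero for almost all $\rho$.

\begin{thrm}\label{spin}
In a decomposed tower over any non-archimedean local field, the discrete series $\sigma$ of $G_n$ are in bijection with the admissible triples satisfying $n=n_0+\sum_\rho n_\rho d_\rho$. The following holds.
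\begin{enumerate}[(1)]
\item The partial cuspidal support of $\sigma$ is $\sigma_c$. If $2m_\rho\in\Z$ and $0<a\in2m_\rho+1+2\Z$, then $a\in\Jord_\rho$ if and only if $\delta_\rho(a,a)\rtimes\sigma$ is irreducible.
\item $\sigma$ is strongly positive if and only if $\eta_\rho(a)=1$ for all $\rho$ and all $a\in\Jord_\rho$ with $a\ge1$.
\item Let $a\in\Jord_\rho$ and $b=a_-$. If $\epsilon_\rho(b,a)=1$, then $\sigma\hookrightarrow\delta_\rho(b,a)\rtimes\sigma'$, where $\sigma'$ is attached to the subordinated triple. If $2m_\rho\in\Z$, then $\epsilon_\rho(b,a)=1$ if and only if $\sigma\hookrightarrow\delta_\rho(-b,a)\rtimes\pi$ for some $\pi$.
\item In (3), suppose that $2m_\rho\in\Z$, $b>0$ and $\epsilon_\rho(b,a)=1$. There is a unique irreducible summand $\theta$ of $\delta_\rho(b,b)\rtimes\sigma'$ such that $\sigma$ is the socle of $\delta_\rho(-b,a)\rtimes\theta$. Moreover:
\begin{enumerate}[(i)]
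\item if $c_-=a$, then $\epsilon_\rho(a,c)=1$ if and only if a Jacquet module of $\theta$ has a constituent of the form $\delta_\rho(-b,c)\otimes\pi$;
\item if $c=b_-\ge0$, then $\epsilon_\rho(c,b)=1$ if and only if a Jacquet module of $\theta$ has a constituent of the form $\delta_\rho(-c,b)\times\delta_\rho(-c,b)\otimes\pi$.
\end{enumerate}
\end{enumerate}
\end{thrm}

For split linear groups in characteristic zero this is the theorem of Kim and Mati\'c; Remark \ref{dict} gives the dictionary. Proposition \ref{example} exhibits $m=3/4$ on the double cover of $GSpin_9$, so integral Jordan blocks do not suffice for covers. Both theorems are relative to cuspidal data. We do not compute the numbers $m$ in general, nor $R$ and $\natural$ for arbitrary covers.

Section 2 collects the results that we quote. Section 3 constructs the Hecke module attached to a representation, and Section 4 extracts Jordan blocks and signs from it. The two theorems and the example are proved in Section 5.

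\section{Preliminaries}

Let $G$ be as in Theorem \ref{general}. Its parabolic and Levi subgroups are the preimages of those of the linear group, and unipotent radicals lift canonically and equivariantly \cite[Appendix~I]{MW}. We write $i_P$ and $r_P$ for normalized induction and Jacquet functors. Frobenius reciprocity, the second adjointness of $i_{\bar P}$ and $r_P$, the geometric lemma, the theory of cuspidal support and Casselman's criterion hold as for linear groups \cite{BJ,FP,HW}. Discrete series are irreducible and have unitary central character.

Fix a cuspidal pair $(M,\tau)$. Put $\fa=\fa_M$, and let $H_M:M\to\fa$ be normalized by $e^{\langle\chi,H_M(g)\rangle}=|\chi(g)|$ for rational characters $\chi$. Then $\tau_\lambda=\tau\otimes e^{\langle\lambda,H_M\rangle}$. Let $\Phi$ be the set of reduced roots of the split centre of $M$, and $W\subset N_G(M)/M$ the stabilizer of $\tau$. A parabolic subgroup $P$ with Levi factor $M$ determines positive roots $\Phi(P)$ and a closed chamber $C_P\subset\fa$. Casselman's criterion takes the following form. An irreducible $\pi$ supported on a real twist of $\tau$ is a discrete series if and only if, for every such $P$ and every $\tau_\lambda$ in $r_P\pi$, the form $\lambda$ vanishes on $\fa_G$ and is positive on $C_P\setminus\fa_G$.

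Let $K$ be the preimage of a special maximal compact subgroup in good position, used to normalize measures. The standard intertwining operators $I_{P'|P}(\lambda):i_P\tau_\lambda\to i_{P'}\tau_\lambda$ are meromorphic and compatible with induction in stages and with conjugation by $N_K(M)$. They satisfy
\begin{equation}\label{product}
I_{P''|P'}\,I_{P'|P}=I_{P''|P}\prod_{\alpha\in\Phi(P)\cap\Phi(P'')\setminus\Phi(P')}j_\alpha ,
\end{equation}
where $j_\alpha=j_{-\alpha}$ is the inverse of the $\mu$-function of the Levi subgroup $M_\alpha$ in which $M$ is maximal; see \cite[\S2.4]{Li} and \cite[\S3]{HW}. The next result extends theorems of Harish-Chandra and Silberger to covers.

\begin{thrm}[\cite{FS,He2}; see {\cite[\S3]{HW}}]\label{rankone}
For each $\alpha\in\Phi$, one of the following holds on the real space $\fa^*$.
\begin{enumerate}[(a)]
\item The intertwining operator in $M_\alpha$ is regular and invertible, $j_\alpha$ has no zeros or poles, and $j_\alpha(0)>0$. The representation of $M_\alpha$ induced from $\tau_\lambda$ reduces exactly when $\alpha^\vee(\lambda)=0$ and a nontrivial element of $N_{M_\alpha}(M)/M$ fixes $\tau$.
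\item A reflection $s_\alpha\in N_{M_\alpha}(M)/M$ fixes $\tau$. The only pole of the operator is a simple one along $\alpha^\vee=0$. We have $j_\alpha=u_\alpha\cdot(1-h_\alpha^{-2})$, where $h_\alpha\in\R_{>0}\alpha^\vee$, $u_\alpha$ has no zeros or poles, and $u_\alpha(0)>0$. The induced representation reduces exactly when $h_\alpha(\lambda)=\pm1$.
\end{enumerate}
\end{thrm}

Let $\Sigma$ be the set of roots in case (b). The set $\{h_\alpha\}$ is $W$-stable, so it is a root system, in the sense of reflection groups, for the Weyl group $W_\Sigma=\langle s_\alpha\rangle$. With $\Sigma^+=\Sigma\cap\Phi(P)$ we have $W=W_\Sigma\rtimes R$, where $R$ is the stabilizer of $\Sigma^+$. If the relative root system of $G$ is classical, then $W$ acts by signed permutations of the blocks of $M$, so $\Sigma$ has no exceptional components.

Next we recall graded Hecke algebras \cite{Lu}. Take a root system on a real vector space, with Weyl group $W_0$, algebra of polynomial functions $S$, and invariant real parameters $k_\alpha$. Put $c_\alpha=k_\alpha/\alpha^\vee$. The graded Hecke algebra is $S\otimes\C[W_0]$, with $w$ written as $T_w$ and with
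\[
T_sf-(sf)T_s=c_\alpha(f-sf)\qquad(s=s_\alpha\text{ simple},\ f\in S).
\]
It embeds in $\operatorname{Frac}(S)\rtimes W_0$ by
\begin{equation}\label{lusztig}
T_s\longmapsto(1-c_\alpha)s+c_\alpha .
\end{equation}
It is isomorphic to its opposite by $f\mapsto f$, $T_w\mapsto T_{w^{-1}}$. We write $\HH(\Sigma)$ for the algebra on $\fa^*$ with $c_\alpha=1/h_\alpha$.

All modules are finite-dimensional with real $S$-weights, and weights are counted with multiplicity. Suppose that the roots span. A module is \emph{tempered} if its weights are nonnegative on the closed positive chamber. A simple module is a \emph{discrete series} if its weights are positive on that chamber minus $0$.

\begin{thrm}[{\cite[Theorem~1.2 and \S\S3,\,8]{Ch}}]\label{chan}
If the roots span, then
\[
\EP(X,Y):=\sum_i(-1)^i\dim\operatorname{Ext}^i(X,Y)=\frac1{|W_0|}\sum_{w\in W_0}\det(1-w)\operatorname{tr}_X(T_w)\operatorname{tr}_Y(T_w).
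\]
If $X$ is tempered and $Y$ is a discrete series, then $\EP(X,Y)$ is the multiplicity of $Y$ in $X$.
\end{thrm}

Thus $\EP$ comes from a positive semidefinite form on the class functions on $W_0$. It vanishes on modules coinduced from proper parabolic subalgebras. Its rank is the number of elliptic conjugacy classes, which is $1$ in type $A$ and the number $\mathsf p(n)$ of partitions of $n$ in type $B_n$. In particular the only discrete series in type $A$ is the one-dimensional Steinberg module.

\section{Invariants of discrete series I: the Hecke module}

For an $S$-module $X$, let $\tau\otimes X$ be the representation $g\mapsto\tau(g)\otimes e^{H_M(g)}$ of $M$. This identifies $S$-modules with the representations of finite length whose constituents are real twists of $\tau$. Indeed, choose a central lattice in $M$ which $H_M$ maps isomorphically onto a lattice of $\fa$. Its action on such a representation, divided by the central character of $\tau$, has positive eigenvalues, and taking logarithms defines the action of $S$. After removing the factor $e^{H_M}$, the lattice acts by a character, so the resulting cuspidal representation is a multiple of $\tau$.

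Let $\mathcal C_\tau$ be the category of representations of $G$ of finite length whose constituents are supported on real twists of $\tau$. For linear groups the following is due to Solleveld \cite{So1}.

\begin{thrm}\label{equiv}
There is an equivalence $\cF$ from $\mathcal C_\tau$ to the category of modules over $\HH_\tau=\HH(\Sigma)\rtimes\C[R,\natural]$, depending on $P$ only through $\Sigma^+$, with these properties.
\begin{enumerate}[(1)]
\item $\tau\otimes\cF(\pi)$ is the summand of $r_P\pi$ formed by the real twists of $\tau$.
\item If $Q\supset P$ has Levi factor $L\supset M$, then the algebra $\HH^L_\tau$ attached to $L$ is a subalgebra of $\HH_\tau$. The component of $r_Q$ in $\mathcal C^L_\tau$ corresponds to restriction, and $i_Q$ to coinduction.
\item An irreducible $\pi$ is a discrete series if and only if the weights of $\cF(\pi)$ vanish on $\fa_G$ and are positive on $C\setminus\fa_G$, where $C$ is the closed chamber of $\Sigma^+$.
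\end{enumerate}
\end{thrm}

\begin{proof}
Let $A$ be the ring of complex-valued real-analytic functions on $\fa^*$, and $A'$ its field of fractions. Let $\cS_{P'}=i_{P'}(\tau\otimes A)$ be the space of analytic families $\lambda\mapsto f_\lambda\in i_{P'}\tau_\lambda$, and put $\cS=\cS_{\bar P}$. Define
\[
n_\alpha=j_\alpha^{1/2}\quad(\alpha\notin\Sigma),\qquad n_\alpha=u_\alpha^{1/2}(1-1/h_\alpha)\quad(\alpha\in\Sigma),
\]
using the square roots in $A^\times$ which are positive at $0$. This family is $W$-equivariant, and $n_\alpha n_{-\alpha}=j_\alpha$. By (\ref{product}), the operators
\[
N_{P''|P'}=I_{P''|P'}\prod_{\alpha\in\Phi(P')\setminus\Phi(P'')}n_\alpha^{-1}
\]
compose transitively. By Theorem \ref{rankone} they are regular at $\lambda=0$, and
\begin{equation}\label{same}
N_{P''|P'}:\cS_{P'}\to\cS_{P''}\ \text{ is an isomorphism if }\ \Sigma\cap\Phi(P')=\Sigma\cap\Phi(P'').
\end{equation}

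Let $\widetilde W$ be the group of pairs $(n,\phi)$, where $n\in N_G(M)$ and $\phi\,\tau(g)\phi^{-1}=\tau(ngn^{-1})$ for $g\in M$, modulo the pairs $(g,\tau(g))$. It is a central extension of $W$ by $\C^\times$. Represent $w\in\widetilde W$ by a pair with $n\in K$, and set
\[
(\cN_wf)_{w\lambda}(g)=\phi\bigl((N_{w^{-1}\bar P|\bar P}f)_\lambda(n^{-1}g)\bigr).
\]
This defines a semilinear action of $\widetilde W$ on $A'\otimes_A\cS$, commuting with $G$. The isomorphisms (\ref{same}) intertwine these actions, so all that follows depends only on $\Sigma^+$. Define $\cI_w$ in the same way with $I$ in place of $N$. Then
\begin{equation}\label{lead}
\cI_w\in A^\times\cdot\prod_{\alpha\in\Sigma^+\setminus w\Sigma^+}(1-1/h_\alpha)\cdot\cN_w .
\end{equation}

\claim{1}{The opposite algebra of $\HH_\tau$ acts on $\cS$.}
Let $\alpha$ be simple in $\Sigma^+$, and put $s=s_\alpha$, $h=h_\alpha$. Changing $P$ within the chamber $C$, we may assume that $\alpha$ defines a wall of $C_P$. Then $\cN_s$ is induced from $M_\alpha$. At $\lambda=0$ it is a nonzero scalar, since the representation of $M_\alpha$ induced from $\tau$ is irreducible. It is the same scalar along the whole hyperplane $h=0$, because moving in it is twisting by characters of $M_\alpha$.

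It follows that every element of $W_\Sigma$ has a unique lift $w$ with $\cN_w=1$ at $\lambda=0$. These lifts form a normal subgroup, so $\widetilde W=W_\Sigma\rtimes\widetilde R$. Let $\natural$ be the inverse of a cocycle defining $\widetilde R$. Using the distinguished lift of $s$, put
\[
T_s=(1-1/h)\cN_s+1/h=\cN_s+h^{-1}(1-\cN_s).
\]
The first expression is regular where $h\ne0$, by (\ref{lead}) and Theorem \ref{rankone}. The second is regular near $h=0$, since $f-\cN_sf$ vanishes on that hyperplane. So $T_s$ preserves $\cS$. The $\cN_r$ with $r\in\widetilde R$ preserve $\cS$ by (\ref{same}). Now (\ref{lusztig}) gives the claim.

For $w=w_0r\in W_\Sigma\rtimes R$ we choose a lift of $r$ and put $T_w=T_{w_0}\cN_r$.

\claim{2}{For every $\lambda\in\fa^*$, the maps $\cS\to i_{\bar P}\tau_\lambda$, $f\mapsto(T_wf)_\lambda$, $w\in W$, are linearly independent.}
The value $(\cI_wf)(1)$ is given by an integral over the Bruhat cell $\bar P\backslash\bar Pw^{-1}\bar P$. For $v\in W$ choose a section $f_v$, whose restriction to $K$ is independent of $\lambda$, supported in a small neighbourhood of the point $\bar Pv^{-1}$. We can make the support avoid the closures of all other cells of the same or smaller dimension, and make $e_v=(\cI_vf_v)(1)$ a nonzero constant vector. If $W$ is ordered by the dimensions of the cells, the matrix $\bigl(\langle(\cI_wf_v)(1),e_v\rangle\bigr)_{w,v}$ is triangular with nonzero constant diagonal.

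Expanding $T_w$ along a reduced word and using (\ref{lead}), we find
\[
T_w\in A^\times\cI_w+\sum_{w'}A'\,\cI_{w'},
\]
where $w'$ runs over the elements of smaller length with respect to $\Sigma^+$. This change of basis is triangular for a possibly different order, but its determinant still lies in $A^\times$. So the matrix $\bigl(\langle(T_wf_v)(1),e_v\rangle\bigr)_{w,v}$, which has entries in $A$, has determinant in $A^\times$. Evaluating at $\lambda$ proves the claim.

Now define
\[
\cF(\pi)=\varinjlim_{\mathfrak i}\Hom_G(\cS/\mathfrak i\cS,\pi),
\]
where $\mathfrak i$ runs over the ideals of finite codimension in $S$. Ideals generated by $W$-invariants are cofinal, so $\cF(\pi)$ is an $\HH_\tau$-module. The quotient $A/\mathfrak iA$ is the part of $S/\mathfrak i$ supported at real points, as one sees by dividing by polynomials in one coordinate at a time. Second adjointness therefore gives (1). In particular $\cF$ is exact, and
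\begin{equation}\label{adj}
\Hom_G\bigl(i_{\bar P}(\tau\otimes X),\pi\bigr)=\Hom_S\bigl(X,\cF(\pi)\bigr).
\end{equation}

\claim{3}{$\cF$ is an equivalence.}
An irreducible $\pi\in\mathcal C_\tau$ is a quotient of some $i_{P'}\tau_\lambda$. Conjugating by $W_\Sigma$ and applying (\ref{same}), we may take $P'=\bar P$. Hence $\cF$ kills no nonzero object. It kills the cokernel of the natural map $i_{\bar P}(\tau\otimes\cF(\pi))\to\pi$, so this map is surjective for all $\pi\in\mathcal C_\tau$.

The natural map $\HH_\tau\otimes_SX\to\cF(i_{\bar P}(\tau\otimes X))$ is injective for one-dimensional $X$ by Claim 2. Both sides then have dimension $|W|$, by the geometric lemma. By exactness the map is an isomorphism for every $X$. With (\ref{adj}), this shows that $\cF$ is bijective on morphisms out of $i_{\bar P}(\tau\otimes X)$. Every object of $\mathcal C_\tau$ is the cokernel of a map between two such representations, and every $\HH_\tau$-module is the cokernel of a map between two modules $\HH_\tau\otimes_SX$. So $\cF$ is fully faithful and essentially surjective.

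In (2) we have $\cS=i_{\bar Q}\cS^L$. The simple roots of $\Sigma^L$ are simple in $\Sigma$, we have $R^L\subset R$, and the operators defined for $L$ induce those defined for $G$. Second adjointness gives the assertion on $r_Q$, and the assertion on $i_Q$ follows by taking right adjoints. Finally, by $W_\Sigma$-conjugation it suffices to test Casselman's criterion on those $P'$ for which $C_{P'}\subset C$. These chambers cover $C$, and all of them give the same functor $\cF$. This proves (3).
\end{proof}

\section{Invariants of discrete series II: Jordan blocks and signs}

Fix a real $m\ge0$. Let $\HH_n=\HH_n(m)$ be the graded Hecke algebra of type $B_n$ on $\R^n$ whose simple $c_\alpha$ are $1/(x_i-x_{i+1})$ and $m/x_n$. Weights are words $(x_1,\dots,x_n)$. A simple module is a discrete series when all nonempty initial parts of its weights have positive sum.

Let $\mathbb A_\ell$ be the algebra of type $A_{\ell-1}$ on $\R^\ell$. We write $\times$ and $\rtimes$ for coinduction from $\mathbb A_k\otimes\mathbb A_\ell$ and from $\mathbb A_\ell\otimes\HH_{n-\ell}$. By Theorem \ref{equiv} for $GL_\ell$, Zelevinsky's theory \cite{Ze} applies to $\mathbb A_\ell$. For $a+b\in2\Z_{>0}$, let $\delta(b,a)$ be the one-dimensional module whose weight is the \emph{string}
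\[
\langle b,a\rangle=\Bigl(\frac{a-1}2,\frac{a-3}2,\dots,-\frac{b-1}2\Bigr).
\]
The sum of this string has the sign of $a-b$. We use four standard facts.
\begin{enumerate}[(W1)]
\item The set of weights of a module is stable under exchanging adjacent entries whose difference is not $\pm1$, and under negating the last entry if it is not $\pm m$.
\item The weights of $\delta(b,a)\rtimes\pi$ are the shuffles of three words $u,v,w$. Here $u$ and $v$ are initial parts of $\langle b,a\rangle$ and $\langle a,b\rangle$, of total length $(a+b)/2$, and $w$ is a weight of $\pi$.
\item Every simple module embeds in some $\delta(a_1,b_1)\times\dots\times\delta(a_k,b_k)\rtimes\pi_0$, where $\pi_0$ is a discrete series and $a_1-b_1\ge\dots\ge a_k-b_k\ge0$. It is tempered exactly when all $a_i=b_i$, and a discrete series exactly when $k=0$ \cite{Ev,So2}.
\item Suppose that a simple $\pi$ has a weight beginning with $\langle b,a\rangle$, and none beginning with an entry of this string other than the first. Then $\pi\hookrightarrow\delta(b,a)\rtimes\pi_1$ for some simple $\pi_1$.
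\end{enumerate}
The last fact holds because every other simple module with the central character of $\delta(b,a)$ has a weight beginning with such an entry.

Suppose that a shuffle in (W2) begins with a string $z$. Cut $z$ into maximal \emph{runs}, each coming from one of $u,v,w$. There is at most one run from $u$ and one from $v$, and they are initial parts of these words. By (W1), each run from $w$ can be moved past the earlier runs from $w$, so it is the beginning of a weight of $\pi$.

Consider formal sums of symbols $[a]$, $a\in\R$, subject to $[-a]=-[a]$ and $[0]=0$. Coefficients always refer to the basis $[a]$, $a>0$. For a simple module $\pi$ with a weight $(x_1,\dots,x_n)$, put
\[
\JJ(\pi)=\sum_{a\in J_0}[a]+\sum_{i=1}^n\bigl([2x_i+1]-[2x_i-1]\bigr).
\]
This depends only on the multiset $\{|x_i|\}$, that is, on the central character, and it determines that multiset. Every constituent of $\delta(b,a)\rtimes\pi$ has invariant $[a]+[b]+\JJ(\pi)$.

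To a partition $\beta$ of $n$ attach the \emph{diagram} $Y=\{2m+1+2(\beta_i-i):i\ge1\}$, a subset of $\Lambda=2m+1+2\Z$. We call $n$ its size. The \emph{content} of the box $(i,j)$ is $m+j-i$. Adding a box of content $x$ replaces $2x-1\in Y$ by $2x+1$. Hence, summing over the contents $x$,
\[
\JJ(Y):=\sum_{y\in Y,\ y>0}[y]+\sum_{y\in\Lambda\setminus Y,\ y<0}[-y]=\sum_{a\in J_0}[a]+\sum_x\bigl([2x+1]-[2x-1]\bigr).
\]
Call $Y$ \emph{regular} if no coefficient of $\JJ(Y)$ equals $2$. In that case let $J$ be the support of $\JJ(Y)$, with $\eta=1$ on the terms of the first sum and $\eta=-1$ on those of the second.

A subset of $\Lambda$ is a diagram exactly when it arises from the diagram of the empty partition by removing and inserting equally many elements. In terms of $(J,\eta)$ this is the inequality of Definition \ref{adm}. For $m\in\frac12+\Z$, its two solutions $\eta(0)=1$ and $\eta(0)=-1$ correspond to $0\in Y$ and $0\notin Y$. So \emph{regular diagrams of size $n$ are the same as $m$-admissible pairs of rank $n$}. If $2m\notin\Z$, then $\Lambda\cap-\Lambda=\emptyset$, so every $Y$ is regular and is determined by $\JJ(Y)$.

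A \emph{move} $Y\to Y'$ replaces some $p\in Y$ by some $q\in\Lambda\setminus Y$ with $q<p$, where no element of the support of $\JJ(Y)$ lies strictly between $|p|$ and $|q|$. Its \emph{type} is $(b,a)$, where $b\le a$ and $\{a,b\}=\{p,-q\}$. Then $\JJ(Y)=[a]+[b]+\JJ(Y')$. Passing to a subordinated pair is a move of type $(a_-,a)$. If $a\in J$, $0<c<a$, $a-c\in2\Z$ and $J\cap[c,a)=\emptyset$, then replacing $a$ by $c$ with the same sign is a move of type $(-c,a)$.

\begin{lemma}\label{extend}
Let $\pi$ be a discrete series of $\HH_n$, and let $\pi\hookrightarrow\delta(b,a)\rtimes\pi_1$ with $\pi_1$ simple. Then $|b|<a$. If $\pi_1$ is not a discrete series, there is such an embedding with $b$ replaced by some $b'$ satisfying $b'>b$ and $b'\ge-b$.

Assume in addition that $\JJ$ has nonnegative coefficients on all discrete series of rank less than $n$. If a weight of $\pi$ begins with $\frac{a-1}2$, then $a>0$ and $[a]$ has positive coefficient in $\JJ(\pi)$.
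\end{lemma}

\begin{proof}
We have $a+b>0$, and $a>b$ because $\pi$ is a discrete series. If $\pi_1$ is not one, (W3) gives $\pi_1\hookrightarrow\delta(b',a')\rtimes\pi_2$ with $b'\ge a'$. Then $\pi\hookrightarrow\zeta\rtimes\pi_2$ for a simple subquotient $\zeta$ of $\delta(b,a)\times\delta(b',a')$. No weight of $\pi$ begins with $\langle b',a'\rangle$, so $\zeta$ does not embed in $\delta(b',a')\times\delta(b,a)$. Thus the two segments are linked, $b'>b$, $a'+b\ge0$, and $\zeta=\delta(b',a)\times\delta(b,a')$. This gives the new embedding, and $b'\ge a'\ge-b$.

For the last assertion, start from the embedding with a string of length one and take $b$ maximal. Then $\pi_1$ is a discrete series and $\JJ(\pi)=[a]+[b]+\JJ(\pi_1)$ with $|b|<a$.
\end{proof}

\begin{lemma}\label{oper}
Let $\pi$ be simple with $\JJ(\pi)=\JJ(Y)$. Put $\Pi_s=\delta(b-2s,a+2s)\rtimes\pi$ and $\Pi'_s=\delta(a+2s,b-2s)\rtimes\pi$. There are rational families of homomorphisms $B(s):\Pi_s\to\Pi'_s$ and $B'(s):\Pi'_s\to\Pi_s$, each of order at most $0$ at $s=0$, whose composite is a scalar $j(s)$. Moreover:
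\begin{enumerate}[(a)]
\item if $2m\notin\Z$ and $\{a,b\}=\{p,-q\}$ with $q\in Y$, $p\in\Lambda\setminus Y$, then $j(0)=0$;
\item if $2m\in\Z$, $a=b$, and $[a]$ has coefficient $1$ in $\JJ(Y)$, then $j$ has a pole at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ reverse and negate the first $(a+b)/2$ coordinates. Let $\iota_w$ be the product of the elements $T_{s_\alpha}-c_\alpha$ along a reduced word for $w$. By (\ref{lusztig}), $\iota_w$ is $w$ times a product of factors $1\pm c_\alpha$, and $\iota_w^2=\prod(1-c_\alpha^2)$. Both products run over the positive roots outside the Levi subsystem. Also $\iota_w=T_w+\sum_{v<w}f_vT_v$, where only these roots occur in the denominators of the $f_v$. Both operators are given by $\varphi\mapsto\varphi(\iota_w\,\cdot\,)$. For $\varphi$ supported on the coset of $w$ we have $\varphi(\iota_w)=\varphi(T_w)$, so their orders are at most $0$.

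Put $f(t)=1-t^{-2}$ and $g(t)=(t-m)\prod_xf(t-x)$, where $x$ runs over the contents of $Y$. With $z,z'$ running over the entries of $\langle b,a\rangle$,
\[
j(s)=\pm j_0(s)\prod_zg(z+s)\,g(-z-s),\qquad j_0(s)=\prod_z(z+s)^{-2}\prod_{z<z'}f(z+z'+2s).
\]
By induction on the number of boxes, $g$ has order $\one_Y(2t-1)-\one_Y(2t+1)$ at every real $t$. Telescoping, we see that $j/j_0$ has order
\[
\one_Y(-b)-\one_Y(a)+\one_Y(-a)-\one_Y(b)
\]
at $0$. In case (a) this equals $1$, and $j_0$ has order $0$ because no $z$ or $z+z'$ is an integer. In case (b) it equals $0$. The order of $j_0$ is then $2\lfloor\frac{a-1}2\rfloor-2\lfloor\frac a2\rfloor$, diminished by $2$ if $a$ is odd, so it is $-2$.
\end{proof}

\begin{thrm}\label{hecke}
For every real $m\ge0$ there is a bijection $Y=(J,\eta)\mapsto\pi_Y$ from the $m$-admissible pairs of rank $n$ to the discrete series of $\HH_n(m)$, with these properties.
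\begin{enumerate}[(1)]
\item $\JJ(\pi_Y)=\sum_{a\in J}[a]$.
\item For every move $Y\to Y'$ of type $(b,a)$ between regular diagrams, $\pi_Y\hookrightarrow\delta(b,a)\rtimes\pi_{Y'}$.
\item Let $2m\in\Z$, $a\in J$ and $b=a_-$. Then $\epsilon(b,a)=1$ if and only if a weight of $\pi_Y$ begins with $\langle-b,a\rangle$. In that case, with $Y'$ the subordinated pair, the socle of $\delta(b,a)\rtimes\pi_{Y'}$ is the sum of the $\pi_Z$ over the moves $Z\to Y'$ of type $(b,a)$. There are two such $Z$ if $b>0$, and one if $b=0$.
\item All entries of all weights of $\pi_Y$ are positive if and only if $\eta(a)=1$ for all $a\in J$ with $a\ge1$.
\end{enumerate}
\end{thrm}

\begin{proof}
We construct the bijection and prove (1) and (2) by induction on $n$, first for $2m\notin\Z$ and then for $2m\in\Z$. By induction, $\JJ$ has nonnegative coefficients on discrete series of smaller rank. So Lemma \ref{extend} applies, and (W3) shows that
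\begin{equation}\label{free}
\text{a simple tempered module is a discrete series if all coefficients of its $\JJ$ are at most $1$.}
\end{equation}

\claim{1}{Let $2m\notin\Z$, and let $Y\to Y'$ be a move of type $(b,a)$. Then $\Pi=\delta(b,a)\rtimes\pi_{Y'}$ has at most one non-tempered constituent, counted with multiplicity.}
Here $|b|<a$, and the support $J'$ of $\JJ(Y')$ does not meet $(|b|,a]$. Embed a non-tempered constituent $\pi$ as in (W3). A weight of $\Pi$ then begins with $z=\langle a_1,b_1\rangle$, where $a_1>|b_1|$. In any shuffle giving such a weight, the last run of $z$ has negative sum, so it comes from $v$. Hence it is $\langle a_1,b\rangle$, and $b\le b_1<a_1\le a$. No run comes from $u$, since $\frac{a-1}2$ is not an entry of $z$.

If $b<b_1$, the rest of $z$ is a run $\langle-b,b_1\rangle$ from $w$. Its sum is positive, so $b_1>|b|$, and $b_1\in J'$ by Lemma \ref{extend}. This is impossible. So $b_1=b$, and $z$ comes entirely from $v$.

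Suppose that $a_1<a$. Then $[a_1]$ has coefficient $0$ in $\JJ(Y)=\JJ(\pi_0)+\sum_i([a_i]+[b_i])$. Since all $a_i$ are positive, some $b_i$ equals $-a_1$. But then $a_i-b_i>2a_1>a_1-b_1$, contradicting the order in (W3).

Thus $\pi\hookrightarrow\delta(a,b)\rtimes\pi_1$ for a simple $\pi_1$ all of whose weights are weights of $\pi_{Y'}$. So $\pi_1$ is a discrete series with invariant $\JJ(Y')$, and by induction $\pi_1\cong\pi_{Y'}$. Hence $\pi$ accounts for all the $\dim\pi_{Y'}$ weights of $\Pi$ which begin with $\langle a,b\rangle$. The claim follows.

\claim{2}{The bijection exists and satisfies (1) and (2) when $2m\notin\Z$.}
Keep the notation, and put $\Pi'=\delta(a,b)\rtimes\pi_{Y'}$. The leading Laurent coefficients of the operators in Lemma \ref{oper} are nonzero homomorphisms $B:\Pi\to\Pi'$ and $B':\Pi'\to\Pi$. By part (a) of that lemma, $BB'=0$, so $\ker B\ne0$. Every nonzero submodule of $\Pi'$ has a weight beginning with $\langle a,b\rangle$, so the image of $B$ is not tempered. By Claim 1, $\ker B$ is tempered. By (\ref{free}), $\Pi$ has a discrete series submodule, whose invariant is $\JJ(Y)$.

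Every diagram of size $n>0$ admits a move. Indeed, its largest element is positive, so $\eta$ takes the value $1$. If $\eta$ also takes the value $-1$, there is a subordinated pair. Otherwise removing any corner box is a move. We have therefore found $\mathsf p(n)$ discrete series with distinct invariants. By Theorem \ref{chan} the discrete series are orthonormal for a form of rank $\mathsf p(n)$, so there are no others. In particular, the submodule found above does not depend on the move.

\claim{3}{The bijection exists and satisfies (1) and (2) when $2m\in\Z$.}
Take a sequence $m_i\downarrow m$ with $2m_i\notin\Z$, and let $Y_i$ be the diagram for $m_i$ with the same partition as $Y$. We realize the modules $\pi_{Y_i}$ on a fixed vector space so that, along a subsequence, the matrices of the generators converge. Suppose that this has been done in smaller sizes.

Choose moves $Y_i\to Y'_i$ in which the partition of $Y'_i$ is independent of $i$. If $Y$ is not regular, pick $c>0$ with $c\in Y$ and $-c\notin Y$, and take the deformation of the replacement of $c$ by $-c$; it is a move for large $i$. By Claim 2, $\pi_{Y_i}$ is a submodule of $\delta(b_i,a_i)\rtimes\pi_{Y'_i}$, where $(b_i,a_i)$ is the type of the move. The latter modules converge. By compactness of Grassmannians, the submodules converge along a subsequence to an $\HH_n(m)$-module $\pi_Y$. It is tempered, and its constituents have invariant $\JJ(Y)$. By construction,
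\begin{equation}\label{limit}
\pi_Y\subset\delta(c,c)\rtimes\pi_{Y'}\quad\text{if $Y$ is not regular.}
\end{equation}

The characters of the finite Weyl group are eventually constant along the sequence. Hence the $\mathsf p(n)$ modules $\pi_Y$ form an orthonormal basis for $\EP$ modulo its radical. If $Y$ is regular, all constituents of $\pi_Y$ are discrete series by (\ref{free}). By Theorem \ref{chan}, these $\pi_Y$ are simple and pairwise non-isomorphic.

Any discrete series $\pi$ has $\EP(\pi,\pi)=1$, so it pairs nontrivially with some $\pi_Y$ and is a constituent of it. This $Y$ is regular: the coinduced module in (\ref{limit}) is tempered and lies in the radical of $\EP$, so it has no discrete series constituent. This gives the bijection and (1).

Let $Y\to Y'$ be a move between regular diagrams, replacing $p$ by $q$. It deforms to a move $Y_i\to Y'_i$ for large $i$. Indeed, the only possible obstruction is a nonzero position $y\in\{-p,-q\}$ which contributes to $\JJ(Y)$, and hence to $\JJ(Y')$. The position $-y$ contributes to one of these two sums, contradicting regularity. Scale the embeddings of $\pi_{Y_i}$ to have norm $1$. A limit of them is a nonzero homomorphism $\pi_Y\to\delta(b,a)\rtimes\pi_{Y'}$, which proves (2).

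\claim{4}{Property (3) holds.}
Let $Y'=(J',\eta')$ be any admissible pair with $J'=J\setminus\{a,b\}$. We count the shuffles for $\delta(b,a)\rtimes\pi_{Y'}$ which begin with $\langle b,a\rangle$. A run from $w$ begins with $\frac{c-1}2$ for some $c\in J'$ with $c\le a$, so $c<b$. It cannot be the last run, since its sum would be negative. So the last run comes from $u$ or $v$. It then contains all entries of $\langle b,a\rangle$ not exceeding $\frac{b-1}2$, and there is no run from $w$ at all.

This leaves $2\dim\pi_{Y'}$ weights if $b>0$, and $\dim\pi_{Y'}$ weights if $b=0$. By Frobenius reciprocity each simple submodule uses at least $\dim\pi_{Y'}$ of them. The moves $Z\to Y'$ of type $(b,a)$ correspond to the two choices of $\eta(a)$ if $b>0$, and there is exactly one if $b=0$. By (2), the $\pi_Z$ make up the socle.

If $\epsilon(b,a)=1$, then (2) gives the required weight. Conversely, suppose that a weight of $\pi_Y$ begins with $\langle-b,a\rangle$. By Lemma \ref{extend} and (W4), $\pi_Y\hookrightarrow\delta(-b,a)\rtimes\pi_1$ with $\pi_1$ simple. Take $b'$ maximal such that $\pi_Y\hookrightarrow\delta(b',a)\rtimes\pi'$ with $\pi'$ simple. Then $\pi'$ is a discrete series and $b'<a$.

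We have $b'\ge b$. This is clear if $b=0$. If $b>0$, then $\JJ(\pi_1)$ contains $[b]$ twice, so $\pi_1$ is not a discrete series and Lemma \ref{extend} applies. Since $\JJ(Y)=[a]+[b']+\JJ(\pi')$, either $b'=0$ or $b'\in J$. Hence $b'=b$, and the description of the socle gives $\epsilon(b,a)=1$.

\claim{5}{Property (4) holds.}
If $q$ is the smallest element of $\Lambda\setminus Y$ and $n>0$, the smallest content is $\frac{q+1}2$. So the condition on $\eta$ says that all contents are positive.

Let $2m\notin\Z$. There is a surjection $\HH_n\to\C[S_n]$ which sends the last simple reflection to $1$ and $x_i$ to $m+\sum_{j>i}(i\,j)$. The weights of the Specht module of $Y$ are orderings of the contents. If these are positive, that module is a discrete series, so it is $\pi_Y$. Conversely, suppose that all entries of the weights of $\pi_Y$ are positive. By (W1), the last entry of a weight lying in $-m+\Z$ could be moved to the end and negated. So there is no such entry, and the entries are the contents. Both conclusions pass to the limit in Claim 3, because the weights converge and strict positivity at $m$ persists at $m_i$.
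\end{proof}

The algebra $\HH_n(0)$ is $\HH(D_n)\rtimes\Z/2$. The chamber of $D_n$ is the union of two chambers of $B_n$, exchanged by the last sign change, so the two notions of discrete series agree. Let $\vartheta$ be the automorphism which fixes $\HH(D_n)$ and negates the generator of $\Z/2$.

\begin{lemma}\label{typeD}
For $m=0$ we have $\vartheta\pi_{(J,\eta)}\cong\pi_{(J,-\eta)}$. Hence, for $n\ge2$, restriction identifies the $0$-admissible pairs of rank $n$, up to sign, with the discrete series of $\HH(D_n)$.
\end{lemma}

\begin{proof}
Twisting preserves the weights, hence $J$ and $\epsilon$. So the twist is $\pi_{(J,\pm\eta)}$. Let $J\ne\emptyset$, and choose a subordinated pair $(J',\eta')$, obtained by deleting $b<a$. By induction the twist embeds in $\delta(b,a)\rtimes\pi_{(J',-\eta')}$. If $J'\ne\emptyset$, Theorem \ref{hecke}(3) determines the sign.

If $J'=\emptyset$, consider the module coinduced from $\delta(b,a)$ to $\HH(D_n)$. It contains the weight $\langle b,a\rangle$ only once, because the second shuffle changes an odd number $b$ of signs. So its socle is simple, and it occurs in the restrictions of both $\pi_{(J,\eta)}$ and $\pi_{(J,-\eta)}$. By Clifford theory, $\vartheta$ exchanges these two modules. The last assertion is also Clifford theory.
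\end{proof}

\begin{proposition}\label{temp}
Let $2m\in\Z$, and assume that the modules $\delta(c,c)\rtimes\pi_Y$, for $Y$ regular, are semisimple.
\begin{enumerate}[(1)]
\item For $Y=(J,\eta)$ and $0<c\in\Lambda$, the module $\delta(c,c)\rtimes\pi_Y$ is simple if $c\in J$, and has length two otherwise.
\item The assertions of Theorem \ref{spin}(4) hold for the modules $\pi_Y$, with restriction in place of Jacquet modules.
\end{enumerate}
\end{proposition}

In our application, semisimplicity follows from unitarity on the group.

\begin{proof}
(1) Use Lemma \ref{oper} with $a=b=c$. Put $y=x_1+\dots+x_c$ and $X_s=\delta(c-2s,c+2s)\otimes\pi_Y$. By (W2), the generalized kernel $U_0$ of $y$ on $\Pi_0$ has dimension $2\dim\pi_Y$. By Frobenius reciprocity, $\dim\operatorname{End}\Pi_0\le2$.

If $c\notin J$, replace $-c\in Y$ by $c$ to obtain a diagram $Z$. By (\ref{limit}), $\pi_Z\subset\Pi_0$. This submodule is nonzero and proper, since $\EP(\pi_Z,\pi_Z)=1$ and $\EP(\Pi_0,\Pi_0)=0$.

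Let $c\in J$, and suppose that $\Pi_0$ is not simple. Then $\dim\operatorname{End}\Pi_0=2$, so $U_0\cong X_0\oplus X_0$ and $y$ vanishes on $U_0$. For small $s$, let $U_s\subset\Pi_s$ be the spectral subspace of $y$ for the eigenvalues near $0$. It varies analytically, and it is $X_s\oplus X_{-s}$ for $s\ne0$. Under Frobenius reciprocity, $B(s)$ is the projection onto the copy of $X_{-s}$ supported on the longest coset. This is the spectral projection onto $U_s$ followed by $(cs-y)/(2cs)$, so it is regular at $0$. Since $B'(s)=B(-s)$, the function $j$ is regular at $0$, contradicting Lemma \ref{oper}(b).

(2) Write $\Theta=\delta(b,b)\rtimes\pi_{Y'}=\theta_1\oplus\theta_2$ and $D=\delta(-b,a)$. Every weight of $\Theta$ begins with $\frac{d-1}2$ for some $d\in J'\cup\{b\}$. Counting runs, we find exactly $\dim\theta_i$ weights of $D\rtimes\theta_i$ which begin with $\langle-b,a\rangle$. So $D\rtimes\theta_i$ has a simple socle. Since $\delta(b,a)\rtimes\pi_{Y'}\hookrightarrow D\rtimes\Theta$, these two socles are the two modules $\pi_Z$ of Theorem \ref{hecke}(3). This gives the existence and uniqueness of $\theta$.

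In each of (i) and (ii), exactly one of the two $Z$ has the sign in question equal to $1$. So it suffices to show that some $\theta_i$ has the stated constituent, and that this forces the sign $1$ for the socle $\pi$ of $D\rtimes\theta_i$.

In (i), put $E=\delta(-b,c)$. The move of type $(-b,c)$ shows that $\pi_{Y'}$, and hence some $\theta_i$, has a weight beginning with $\langle-b,c\rangle$. For any such $\theta_i$, (W4) gives $\theta_i\hookrightarrow E\rtimes\pi_1$. Then $\pi\hookrightarrow D\times E\rtimes\pi_1\cong E\times D\rtimes\pi_1$, and $\epsilon(a,c)=1$ by Theorem \ref{hecke}(3).

In (ii), put $E=\delta(-c,b)$ and $x=\frac{b-1}2$. By the Mackey formula, the restriction of $\Theta$ has a constituent $E\times E\otimes\pi_1$. If $\theta_i$ has such a constituent, then $\pi$ has a weight beginning with
\[
\bigl(\tfrac{a-1}2,\dots,x+1,\ x,x,\ x-1,x-1,\ \dots,\ \tfrac{c+1}2,\tfrac{c+1}2\bigr).
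\]
An $\mathbb A_3$-module with the weight $(t+1,t,t)$ also has the weight $(t,t+1,t)$, as both simple modules with this central character do. Using this and (W1), move one copy of $x$ to the front, then one copy of $x-1$ to the second place, and so on. We obtain a weight beginning with $\langle-c,b\rangle$, so $\epsilon(c,b)=1$.
\end{proof}

\section{Classification of discrete series}

\begin{proof}[Proof of Theorem \ref{general}]
Every irreducible representation lies in $\mathcal C_\tau$ for exactly one of the chosen pairs. The condition of Theorem \ref{equiv}(3) can hold only if $C/\fa_G$ contains no line, that is, if $\Sigma$ has full rank. In that case $\HH(\Sigma)$ is the tensor product of $\C[\fa_G^*]$ and the algebras of the components. A simple $\HH(\Sigma)$-module satisfies the condition exactly when it is a tensor product of discrete series with weight $0$ on $\fa_G$. By Theorem \ref{hecke} and Lemma \ref{typeD}, these modules correspond to the labels.

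The action of $\HH(\Sigma)$ on $\xi$ extends to $\HH(\Sigma)\rtimes R_\xi$. Indeed, $R$ acts by diagram automorphisms. The stabilizer of $\xi$ in the group of all diagram automorphisms of $\HH(\Sigma)$ is a product of wreath products $\Gamma\wr S_k$ with $\Gamma\subset S_3$. Each tensor factor of $\xi$ extends to its $\Gamma$, since $H^2(\Gamma,\C^\times)=1$, and $S_k$ acts by permuting the factors. Fix such extensions, compatibly along $R$-orbits.

By Clifford theory, the simple $\HH_\tau$-modules containing $\xi$ are those induced from $\xi\otimes\kappa$, for a unique simple $\C[R_\xi,\natural]$-module $\kappa$. Such a module restricts to $\dim\kappa$ copies of $\bigoplus_{\xi'\in R\xi}\xi'$. With Theorem \ref{equiv}, this gives the bijection and (1).

In (2), the vector $x_1+\dots+x_\ell$ lies in $C$. So we may assume that $P\subset Q$ without changing $\Sigma^+$. Let $\xi'$ be the label for $L$ described in (2). By Theorem \ref{hecke}(2), the restriction of $\cF(\sigma)$ to $\HH(\Sigma^L)$ has as a quotient the translate of $\xi'$ by $\lambda$. Hence $\cF(\sigma)$ maps nontrivially to the $\HH^L_\tau$-module coinduced from this translate. That module is a direct sum of translates of the modules attached to triples $(\tau,\xi',\kappa')$. Theorem \ref{equiv}(2) gives the embedding.
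\end{proof}

We turn to decomposed towers. Blocks $\widetilde{GL}_d$ in different positions are identified by conjugating with lifts of permutation matrices. This is unambiguous because distinct blocks commute. A cuspidal pair then has the form $\tau=\rho_1\otimes\dots\otimes\rho_r\otimes\sigma_c$.

\begin{lemma}\label{tower}
In a decomposed tower the following holds.
\begin{enumerate}[(1)]
\item For $\rho\otimes\rho$, the root of $\widetilde{GL}_{2d_\rho}$ is in case (b) of Theorem \ref{rankone}.
\item The sign change of a block replaces $\rho_i$ by a representation $\rho_i^*$ depending only on $\rho_i$ and $\sigma_c$, and leaves the other factors of $\tau$ unchanged.
\item The lifts to $\widetilde W$ of the sign changes of two self-dual blocks commute.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We adapt Olshanski's argument \cite{Ol}. Let $n(x)$ and $\bar n(x)$ be the canonical lifts of the upper and lower block unipotent matrices, $U$ the group of the $n(x)$, and $w=\bar n(-1)n(1)\bar n(-1)$. Then $w^{-1}n(1)\in U\bar n(1)$. If $g$ lifts $\operatorname{diag}(x,1)$, then $n(x)=gn(1)g^{-1}$, so
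\[
w^{-1}n(x)\in U\,(w^{-1}gw)\,g^{-1}\,\bar n(x^{-1}).
\]
Since $w$ lifts $\operatorname{diag}(1,-1)$ times a permutation matrix, $(w^{-1}gw)g^{-1}$ acts by $\rho(g)^{-1}\otimes\rho(g)$.

Choose a vector $e\ne0$ and a small lattice $\mathcal L$ of matrices. Let $f\in\nu^t\rho\times\nu^{-t}\rho$ be supported on $P\bar n(\mathcal L)$ and equal to $e\otimes e$ on $\bar n(\mathcal L)$. For $t>0$,
\[
\int\bigl\langle f(w^{-1}n(x)),e\otimes e\bigr\rangle\,dx=\int_{x^{-1}\in\mathcal L}|\det x|^{-2t}\,|\langle\rho(g)e,e\rangle|^2\,d^\times x .
\]
The last factor is invariant under a subgroup of finite index in the scalars, so the integral tends to infinity as $t\to0$. Hence the intertwining operator has a pole.

(2) First, the lifts of $-1$ are central in $\widetilde{GL}_1$. To see this, let $p\in\widetilde{GL}_2$ lift the transposition, and let $t$ lie in the first block. The element $t\cdot ptp^{-1}$ commutes with $p$. It lies over a scalar, so it commutes with the lifts of unipotent elements, and hence with the preimage of $SL_2$. So it commutes with the lifts of $\operatorname{diag}(-1,1)$, and therefore $t$ does.

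Put $k=n_0$. Let $\zeta$ span the odd part of the centre of the Clifford algebra of $V_k$, and let $v\in H_{k+2}$ be anisotropic. Let $w$ be a lift of $v\zeta$; it represents the sign change of $H_{k+2}$. Let $e$ lift $-1$ in the block $GL_1$ of $H_{k+1}$. The image of $we$ centralizes $GSpin(V_{k+1})$, so the commutator with $we$ is a character of that group. It is trivial on $Spin(V_{k+1})$, which is perfect because $V_{k+1}$ is isotropic. It is trivial on the block $GL_1$, whose preimage commutes with $w$ by hypothesis (after permuting the two planes) and with $e$ by the previous paragraph. These two subgroups generate $GSpin(V_{k+1})$, so the character is trivial. As $e$ centralizes $G_k$, so does $w$.

Conjugating $w$ by permutations of the planes gives elements $w_i$, $i>k$. The sign change of a block is represented by the product of the $w_i$ belonging to it. This product centralizes $G_k$ and the other blocks, which proves (2).

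(3) For $i\ne j$ the commutator $z=[w_i,w_j]$ lies over a scalar. So it belongs to $G_k$, is central there, and does not depend on $i,j$. The sign change of a self-dual block has a lift $(n,\phi)$ in which $n$ is the above product and $\phi$ acts only on the tensor factor of that block. So the commutator of the lifts for blocks of sizes $d,d'$ is the scalar $\sigma_c(z)^{dd'}$, and $z^2=1$. It remains to treat odd $d$. Apply the formula to $\rho\otimes\rho\otimes\sigma_c$, where $\rho$ is the block of size $d$. There $|R|\le2$ by (1), so $\widetilde W$ splits and the commutator is trivial. Hence $\sigma_c(z)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
After conjugation we may assume that $\rho_i\cong\rho_j^*$ only when $\rho_i$ is self-dual. Let $n_\rho$ be the number of factors of $\tau$ isomorphic to $\rho$. By Lemma \ref{tower}(2), $W$ is the product of the groups $W(B_{n_\rho})$ for self-dual $\rho$ and $S_{n_\rho}$ for the others. If $\Sigma$ has full rank, all $\rho_i$ are therefore self-dual. Assume this, and use the exponents of the $\nu_\rho$ as coordinates.

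By Lemma \ref{tower}(1), the part of $\Sigma$ belonging to $\rho$ is $B_{n_\rho}$ with parameter $m_\rho$ if $m_\rho>0$, and $D_{n_\rho}$ if $m_\rho=0$. The group $R$ is generated by the sign changes of the last $\rho$-blocks, for those $\rho$ with $m_\rho=0$. For each such $(\rho,\sigma_c)$, fix one of the two lifts of order two of the sign change of $\rho\otimes\sigma_c$. This amounts to ordering the two summands of $\rho\rtimes\sigma_c$, as in \cite{KM}. By Lemma \ref{tower}(3) these lifts split $\widetilde R$, and
\[
\HH_\tau=\C[\fa_G^*]\otimes\bigotimes_\rho\HH_{n_\rho}(m_\rho).
\]

Reordering blocks with different $\rho$ does not change $\Sigma^+$, and the construction of $\cF$ is compatible with tensor products. So, by Theorem \ref{equiv}(2), the functor $\delta_\rho(b,a)\rtimes-$ corresponds to $\delta(b,a)\rtimes-$ on the factor indexed by $\rho$. The bijection and assertions (2) and (3) now follow from Theorems \ref{equiv} and \ref{hecke}. The representations $\delta_\rho(c,c)\rtimes\sigma$ are unitary, hence semisimple. So Proposition \ref{temp} applies and gives (1) and (4).
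\end{proof}

\begin{remark}\label{dict}
In the setting of \cite{KM} we have $\nu_\rho=\nu$. By \cite{Mo2}, $2m_\rho\in\Z$, and $2m_\rho+1$ has the parity prescribed in \cite{KM} by an $L$-function. On consecutive pairs, the $\epsilon$-function of \cite{KM} is our $\epsilon_\rho$. On single elements it is normalized by $\epsilon(\min\Jord_\rho,\rho)=\epsilon_\rho(0,\min\Jord_\rho)$ in the even case, and we may normalize it by $\epsilon(\max\Jord_\rho,\rho)=\eta_\rho(\max\Jord_\rho)$ if $m_\rho=0$.

The two notions of admissibility agree. The signs $\epsilon(a_-,a)$ determine $\eta$ up to a global sign. Put $d=\sum_{a\in J}\eta(a)+\frac12\eta(0)$, omitting the last term for integral $m$. Deleting consecutive positive elements $b<a$ with $\eta(b)=-\eta(a)$ preserves $d$. For their neighbours $c<b$ and $c'>a$ it gives $\epsilon(c,c')=\epsilon(c,b)\epsilon(a,c')$, which is the subordination rule of \cite{KM}. The process stops when $\eta$ is constant on $J$, and the result is of alternated type exactly when $|d|=m$. Definition \ref{adm} requires $d=m$, which fixes the global sign unless $m=0$.
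\end{remark}

Finally, we show that half-integrality fails for covers of the groups considered in \cite{KM}.

\begin{proposition}\label{example}
Let $F$ be a $p$-adic field with $p$ odd, and let $G$ be the double cover of split $GSpin_9$ studied in \cite{Ka}. There is a cuspidal pair for which $\Sigma$ has type $B_2$, $R=1$ and $m=3/4$. It supports exactly two discrete series, with $J=\{\frac92\}$ and $J=\{\frac12,\frac32,\frac52\}$.
\end{proposition}

\begin{proof}
In $G$, the preimage of the centre $GSpin_1$ is central, the preimage of $GL_4$ is a Kazhdan--Patterson double cover, and the preimage of $Spin_5=Sp_4$ is $Mp_4$. Let $\rho$ be a unitary exceptional cuspidal representation of $\widetilde{GL}_2$. Its restriction to $\widetilde{SL}_2$ is a sum of odd Weil representations $\omega^-_\psi$, and its metaplectic lift to $GL_2$ is a twisted Steinberg representation \cite{GPS,Fl}.

Let $M$ cover $GL_2\times GL_2\times GSpin_1$. Let $\tau$ be a metaplectic tensor product of $\rho$ with itself, extended by a unitary genuine character of the centre. Denote by $x_1,x_2$ the exponents of $\nu$ on the two blocks.

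By \cite[\S3]{Zo}, if a cuspidal representation $\rho$ of an $N$-fold Kazhdan--Patterson cover lifts to the discrete series of a segment of length $k$, then the metaplectic product of $\rho$ and $\nu^s\rho$ reduces at $s=k/N$. Here $k=N=2$, so $x_1-x_2$ is one of the $h_\alpha$.

The group $M\cap Mp_4$ covers $GL_1\times Sp_2$, where $t\in GL_1$ is the scalar $t$ in the second block times $t^{-1}\in GSpin_1$. The restriction of $\tau$ to this group is a sum of representations $\chi\otimes\omega_\psi^-$, and twisting by $\nu^{x_2}$ multiplies $\chi$ by $|\cdot|^{2x_2}$. Changing the central character of $\tau$ multiplies $\chi$ by an arbitrary unitary character.

The odd Weil representation of $Mp_4$ has the irreducible Jacquet module $\chi_\psi|\cdot|^{-3/2}\otimes\omega^-_\psi$, with $\chi_\psi$ unitary \cite{Ku}. So $\chi_\psi|\cdot|^s\rtimes\omega_\psi^-$ reduces at $s=\pm3/2$. Choose the central character so that $\chi_\psi\otimes\omega^-_\psi$ occurs in the restriction of $\tau$. Restricting functions to $Mp_4$ commutes with the corank one intertwining operators, so the corresponding $j_\alpha$ vanishes at $2x_2=3/2$. Thus $x_2/m$ is one of the $h_\alpha$, with $m=3/4$.

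The two reflections generate $N_G(M)/M$, so $\Sigma$ has type $B_2$ and $R=1$. The two admissible pairs of rank $2$ are those of the partitions $(2)$ and $(1,1)$, and Theorem \ref{general} completes the proof.
\end{proof}

\end{document}
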